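# On the Ornstein–Zernike Asymptotics for Finite Clusters in Supercritical Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ornstein–Zernike asymptotics for the truncated two-point function of Bernoulli bond percolation on $\mathbb Z^d$, for every $d\ge3$, every $p\in(p_c,1)$ and every direction. Earlier results required $p$ to be close to $1$. As an application, we show that for $d\geq 3$ the biased random walk on the infinite cluster has zero speed at the critical bias, as conjectured by A. Fribergh and A. Hammond. The main tool is a renormalization scheme that gives exponential tails for a regeneration structure inside finite clusters.

## 1. Introduction

Bernoulli percolation is a basic model of a disordered medium, used for problems ranging from flow in porous materials to conduction in alloys. Away from the critical point its correlations decay exponentially, and a classical problem is to find their exact asymptotic form. The Ornstein–Zernike prediction is that the exponential is multiplied by the distance to the power $-(d-1)/2$. We prove this prediction in the whole supercritical phase when $d\ge3$.

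The subcritical phase is well understood. M. Campanino, J. Chayes and L. Chayes [CCC91] treated the coordinate directions, and M. Campanino and D. Ioffe [CI02] treated all directions. See [CIV08] for random cluster models. These proofs cut a long cluster into irreducible pieces and show that the pieces have exponential tails.

In the supercritical phase one studies connections within a *finite* cluster. Their probability decays exponentially [CCN87, GM90], but they are not monotone events, and the subcritical arguments do not apply. For $d\geq3$ and $p$ close to $1$, the prediction was proved by G. Braga, A. Procacci and R. Sanchis [BPS04] along the axes, and by M. Campanino and M. Gianfelice [CG11] in all directions. As far as we know, it has remained open outside this perturbative regime. In the plane it is false: M. Campanino, D. Ioffe and O. Louidor [CIL10] showed that the power is $-2$.

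Our approach has a parallel in random walks in random environment. In [Gu19], E. Guerra starts from Sznitman's condition $(T)$, which gives information only on the exponential scale. He uses renormalization to control a regeneration structure in a medium where independence is only approximate. The regenerations, introduced by F. Comets and O. Zeitouni [CZ04], are produced by forcing a fixed pattern at a fixed cost. We also use renormalization to control a regeneration structure, although no theorem from these papers is needed. In this analogy, the cluster replaces the trajectory, finite energy replaces ellipticity, and an almost factorization of cluster weights replaces mixing.

Several ideas are borrowed. The renewal equation and its analysis follow [CCC91, CI02]. Surrounding a finite cluster by bad boxes goes back to H. Kesten and Y. Zhang [KZ90]. A. Fribergh and A. Hammond [FH14] observed that long dead ends are narrow when $d\ge3$, and pointed to a regeneration structure inside them. Our counting of local modifications is in the spirit of Kesten's pattern theorem [Ke63].

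We now fix notation. Let $d\ge3$, $p\in(p_c,1)$ and $q=1-p$. Under $\mathbb P$, the edges of $\mathbb Z^d$ are independently open with probability $p$. Let $\mathcal C$ be the vertex set of the open cluster of the origin. We write $|x|$ for the Euclidean norm and measure diameters in the norm $|\cdot|_\infty$. Set
$$
\tau(x):=\mathbb P[x\in\mathcal C,\ |\mathcal C|<\infty],\qquad G(h):=\sum_{x\in\mathbb Z^d}\tau(x)e^{h\cdot x},
$$
and let $\mathcal K$ be the closure of $\{h\in\mathbb R^d:G(h)<\infty\}$.

**Theorem 1.1.** *Let $d\ge3$ and $p\in(p_c,1)$. Then $\mathcal K$ is a convex body whose boundary is real analytic and has positive Gaussian curvature. Let $\xi(x):=\max_{h\in\mathcal K}h\cdot x$. There is a real analytic function $\Psi:\mathbb S^{d-1}\to(0,\infty)$ such that, uniformly as $|x|\to\infty$,*
$$
\tau(x)=(1+o(1))\,\frac{\Psi(x/|x|)}{|x|^{(d-1)/2}}\;e^{-\xi(x)}.
$$

Our second result concerns the biased walk. Given $\ell\in\mathbb S^{d-1}$ and $\lambda>0$, give each open edge $\{x,y\}$ the conductance $e^{\lambda\ell\cdot(x+y)}$. Let $(X_n)$ be the associated reversible walk started at $0$. Conditionally on $|\mathcal C|=\infty$, the ratio $X_n/n$ converges almost surely to a constant $v$ [Sz03].

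Improving on [BGP03, Sz03], Fribergh and Hammond found $\lambda_c(\ell)\in(0,\infty)$ such that $v\cdot\ell>0$ for $\lambda<\lambda_c$ and $v=0$ for $\lambda>\lambda_c$. They conjectured that $v=0$ at $\lambda_c$ [FH14, Section 1.2].

**Theorem 1.2.** *Let $d\ge3$, $p\in(p_c,1)$ and $\ell\in\mathbb S^{d-1}$. Then $2\lambda_c(\ell)\,\ell\in\partial\mathcal K$, and $v=0$ at $\lambda=\lambda_c(\ell)$. At this bias there is also a constant $C<\infty$ such that, almost surely,*
$$
\limsup_{n\to\infty}\frac{\log n}{n}\,X_n\cdot\ell\le C .
$$

We do not prove a matching lower bound on $X_n\cdot\ell$.

Section 2 introduces the renewal structure. Section 3 proves the almost factorization of weights. Section 4 shows that long finite clusters are thin, and is the place where $d\ge3$ is essential. Section 5 combines these results to bound the tails of the irreducible pieces, and proves Theorem 1.1. Section 6 proves Theorem 1.2.

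## 2. The Decay Rate and the Renewal Structure

### 2.1. On the Decay Rate

Two sites are *$*$-adjacent* if they are at $|\cdot|_\infty$-distance $1$. Without the star, adjacency and connectedness refer to nearest neighbours. We use three known facts.

* **(F1)** $\mathbb P[n\le\operatorname{diam}\mathcal C<\infty]\le Ce^{-cn}$. See [Gr99, Theorems 8.18 and 8.21].
* **(F2)** Fix an integer $j\ge1$. The probability that the open edges of $[-jN,jN]^d$ form two distinct clusters of diameter at least $N$ tends to $0$ as $N\to\infty$. See [Gr99, Theorem 7.61 and Lemma 7.104].
* **(F3)** Let $S\subset\mathbb Z^d$ be finite and $*$-connected. Let $\partial^*S$ be the set of sites outside $S$ that are $*$-adjacent to $S$ and are joined to infinity by a nearest-neighbour path avoiding $S$. Then $\partial^*S$ is connected. See [Ke86, Lemma 2.23] and [Ti13].

An *animal* is a finite nonempty connected set of sites. Its *weight* $w(V)$ is the probability that $V$ is the vertex set of an open cluster. Thus
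$$
w(V)=q^{|\partial V|}\rho(V),\tag{2.1}
$$
where $\partial V$ is the set of edges with exactly one endpoint in $V$, and $\rho(V)$ is the probability that the open edges inside $V$ connect $V$. The weight of a family of animals is the sum of their weights. In particular, $\tau(x)=\sum_{V\ni0,x}w(V)$. By (F1),
$$
\tau(x)\le Ce^{-c|x|},\qquad \sum_{V\ni0}w(V)|V|^b<\infty\quad\text{for all }b\geq 0.\tag{2.2}
$$

The set $\mathcal K$ is convex, and (2.2) shows that $0$ is an interior point. It is bounded, because straight segments give $\tau(\pm ne_i)\ge c^{n+1}$.

From now on we fix $h\in\partial\mathcal K$. By convexity, $G(sh)<\infty$ for $s\in[0,1)$. After a lattice symmetry, we may assume that $h_1=|h|_\infty=:a>0$. Constants may depend on $d$, $p$ and $h$. Define the *height* and the *levels* by
$$
t(x):=\frac{h\cdot x}{a},\qquad \Pi_k:=\{x\in\mathbb Z^d:\ k\le t(x)<k+1\},\quad k\in\mathbb Z.
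$$
Along any edge, both the height and the level change by at most $1$. A step $e_1$ increases both by exactly $1$.

The *span* of an animal is $\operatorname{sp}V:=\max_Vt-\min_Vt$. Let $\mathcal A_n$ be the family of animals $V\ni0$ with $\max_Vt\ge n$.

**Lemma 2.1.** *For every $\theta\in(0,a)$ and $b\ge0$,*
$$
w(\mathcal A_n)\le C_\theta\, e^{-\theta n},\qquad \sum_{V\ni0}w(V)|V|^be^{\theta\operatorname{sp}V}<\infty .\tag{2.3}
$$

*Proof.* First, $w(\mathcal A_n)\le\sum_{t(x)\ge n}\tau(x)\le G(\theta h/a)e^{-\theta n}$.

Next take $\theta'\in(\theta,a)$. An animal $V$ has exactly $|V|$ translates containing $0$, and in at least one of them $0$ is a lowest site. Hence
$$
\sum_{V\ni0}\frac{w(V)}{|V|}e^{\theta'\operatorname{sp}V}\le\sum_{V\ni0}w(V)\sum_{x\in V}e^{\theta't(x)}=G(\theta'h/a)<\infty .
$$
The second claim follows from Hölder's inequality and (2.2). ∎

### 2.2. Renewal Structure

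**Definition 2.2.** An edge $\{z,z+e_1\}$ is a *regeneration edge* of the animal $V$ if
$$
V\cap\{t(z)\le t\le t(z)+1\}=\{z,z+e_1\}.
$$
It lies *in* $[0,s]$ if $0\le t(z)$ and $t(z)+1\le s$. An animal is *irreducible* if $0$ is its unique lowest site, it has a unique highest site, and it has no regeneration edge. For instance, $\{0\}$ is irreducible.

A regeneration edge is the only lattice edge between $V_-:=V\cap\{t\le t(z)\}$ and $V_+:=V\setminus V_-$. Both sets are therefore animals, and (2.1) gives
$$
w(V)=pq^{-2}\,w(V_-)\,w(V_+).\tag{2.4}
$$
Conversely, suppose that $V_-$ has the unique highest site $z$ and that $V_+$ has the unique lowest site $z+e_1$. Then $\{z,z+e_1\}$ is a regeneration edge of their union, which we call their *concatenation*. Its other regeneration edges are exactly those of $V_-$ and of $V_+$.

We define four functions on $\mathbb Z^d$.

* $\iota(x)$ is the weight of the animals containing $0$ and $x$ that have no regeneration edge in $[0,t(x)]$. The last condition is void if $t(x)<1$.
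* $f_R(x)$ is the weight of the animals counted in $\iota(x)$ whose unique lowest site is $0$.
* $f_L(x)$ is $pq^{-2}$ times the weight of the animals counted in $\iota(x-e_1)$ whose unique highest site is $x-e_1$.
* $f(x)$ is $pq^{-2}$ times the weight of the irreducible animals with highest site $x-e_1$.

Cut an animal containing $0$ and $x$ at all its regeneration edges in $[0,t(x)]$. By (2.4) and the converse above, we obtain the exact identity
$$
\tau=\iota+f_L*\Big(\sum_{j\ge0}f^{*j}\Big)*f_R.\tag{2.5}
$$

**Lemma 2.3.** *The support of $f$ lies in $\{t\ge1\}$ and generates the group $\mathbb Z^d$.*

*Proof.* The first claim is immediate, and the animal $\{0\}$ gives $f(e_1)>0$. For $i\ge2$, the animal
$$
\{0,\ e_1,\ 2e_1,\ 2e_1+e_i,\ 3e_1+e_i,\ 4e_1+e_i\}
$$
has unique lowest site $0$ and unique highest site $4e_1+e_i$. Cutting it into irreducible pieces writes $5e_1+e_i$ as a sum of points in the support of $f$. ∎

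#### 2.2.1. General Proof Strategy

We must show that the animals in $\mathcal A_n$ without regeneration edges have weight exponentially smaller than $e^{-an}$. A long finite cluster has many levels with boundedly many sites, and can be cut there at bounded cost. After cutting, each piece pays for its own span, so a cluster that often has two distant strands pays for too many levels. Every other cluster passes through a bounded region in many places. In each such place a regeneration edge can be forced.

## 3. On the Almost Factorization of Weights

We need a substitute for (2.4) when the pieces touch along several edges. For an integer $b\ge1$, a *$b$-splitting* of an animal $V$ is a partition of $V$ into animals $V_1,\dots,V_r$ such that, for each $i$, at most $b$ lattice edges join $V_i$ to $V\setminus V_i$.

**Proposition 3.1.** *For every $b\ge1$ and $\theta\in(0,a)$ there is $D\ge1$ such that, for all $r\ge1$,*
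$$
\sum_{V\ni0}\ \sum_{\{V_1,\dots,V_r\}}w(V)\exp\Big(\theta\sum_{i=1}^r\operatorname{sp}V_i\Big)\le D^r,
$$
*where the inner sum runs over the $b$-splittings of $V$ with $r$ parts.*

*Proof.* **Step 1: weights.** Suppose that the open edges inside $V$ connect $V$. Then the open edges inside $V_i$ divide $V_i$ into at most $b$ components. Indeed, if $r\ge2$, each component contains an endpoint of an edge leading to $V\setminus V_i$. For different $i$, these events are independent.

The set $V_i$ is connected in the lattice. So if it has at most $b$ open components, it becomes connected when we open some set $F$ of at most $b$ of its edges. For a fixed $F$, this event has probability at most $p^{-|F|}\rho(V_i)$. There are at most $(2d|V_i|)^b$ choices of $F$. Thus
$$
\rho(V)\le\prod_i(2d|V_i|/p)^b\rho(V_i).
$$
Since also $|\partial V|\ge\sum_i(|\partial V_i|-b)$, formula (2.1) gives
$$
w(V)\le\prod_{i=1}^r\Big(\frac{2d|V_i|}{pq}\Big)^bw(V_i).\tag{3.1}
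$$

**Step 2: positions.** The adjacency graph of the parts is connected. Choose a spanning tree rooted at the part containing $0$, and one lattice edge from each part to each of its children. The *anchor* of a child is the endpoint of this edge that lies in the child. The anchor of the root is $0$.

For each part, record the part together with the ordered list of directed edges to its children, all translated so that the anchor is at the origin. The $r$ records, listed in breadth-first order, determine $V$ and the splitting. A given animal $U\ni0$ occurs in at most $(3d|U|)^b$ different records. By (3.1), the sum in the proposition is at most
$$
\bigg(\sum_{U\ni0}w(U)\Big(\frac{6d^2|U|^2}{pq}\Big)^be^{\theta\operatorname{sp}U}\bigg)^r .
$$
The series converges by (2.3). ∎

## 4. Preliminary Estimates: Long Finite Clusters are Thin

For an animal $V$, set
$$
m_k(V):=|V\cap\Pi_k|,\qquad \Phi(V):=\sum_{k\in\mathbb Z}\sqrt{m_k(V)}.
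$$
For $n\ge1$, let $\mathcal C_n$ be the set of sites joined to $0$ by an open path in $\{t<n\}$. Part (ii) below is used only in Section 6.

**Proposition 4.1.** *There are constants $C,c>0$ and integers $N,n_0\geq 1$ such that, for all $s>0$:*

*(i) $\mathbb P[|\mathcal C|<\infty,\ \Phi(\mathcal C)\ge s]\le Ce^{-cs}$.*

*(ii) If $n$ is a positive multiple of $N$ and $E_n:=\{|\mathcal C|=\infty,\ |\mathcal C_{n+n_0}|<\infty\}$, then $\mathbb P[E_n,\ \Phi(\mathcal C_n)\ge s]\le Ce^{-cs}$.*

*Proof.* **Step 1: good and bad blocks.** The map
$$
\sigma(x):=(\lfloor t(x)\rfloor,x_2,\dots,x_d)
$$
is a bijection of $\mathbb Z^d$. It sends adjacent sites to $*$-adjacent sites. Both $\sigma$ and $\sigma^{-1}$ are $d$-Lipschitz for $|\cdot|_\infty$. For $u\in\mathbb Z^d$, define
$$
B_u:=\sigma^{-1}\big(Nu+[0,N)^d\big),\qquad \Lambda_u:=\sigma^{-1}(Nu)+[-3dN,3dN]^d .
$$
If $|u'-u|_\infty\le1$, then $\Lambda_u$ contains every site within $|\cdot|_\infty$-distance $N$ of $B_{u'}$.

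Call $u$ *good* if both of the following hold, and *bad* otherwise:

* some site of $B_u$ is joined by an open path to a site at $|\cdot|_\infty$-distance $N$ from it;
* the open edges of $\Lambda_u$ form at most one cluster of diameter at least $N$.

This event depends only on the edges of $\Lambda_u$. Sites at mutual $|\cdot|_\infty$-distance greater than $6d^2$ are therefore good independently.

The block $B_u$ contains a box of side of order $N$, so it meets the infinite cluster with probability tending to $1$. Together with (F2), this gives
$$
\varepsilon_N:=\sup_u\mathbb P[u\text{ is bad}]\to0\quad\text{as }N\to\infty.
$$

Call a finite set $\Delta$ a *barrier* if it is connected, consists of bad sites, and meets both the positive and the negative $e_2$-axis. A barrier of size $m$ contains one of $e_2,2e_2,\dots,me_2$. At most $(2d)^{2m}$ connected sets of size $m$ contain a given site. We can thus fix $N$ so large that, for all $m$,
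$$
\mathbb P[\text{there is a barrier of size }m]\le m(2d)^{2m}\varepsilon_N^{\,m/(12d^2+1)^d}\le e^{-m}.\tag{4.1}
$$

**Step 2: proof of (i).** We may assume that $2N\le\operatorname{diam}\mathcal C<\infty$, because $\Phi$ is bounded on smaller clusters. Every site of $\mathcal C$ is then joined by an open path to distance $N$.

The set $S:=\{u:B_u\cap\mathcal C\ne\emptyset\}$ is finite, is $*$-connected and contains $0$. Let $\Delta:=\partial^*S$. If some $u\in\Delta$ were good, a site of $B_u$ would be joined to $\mathcal C$ inside $\Lambda_u$, contradicting $u\notin S$. So every site of $\Delta$ is bad.

On each coordinate line that meets $S$, the two sites just beyond the extreme points of $S$ belong to $\Delta$. By (F3), $\Delta$ is a barrier.

Let $S_j$ and $\Delta_j$ be the intersections of $S$ and $\Delta$ with $\{u_1=j\}$. **Since $d\ge3$**, a point of $S_j$ is determined by the two lines through it in the directions $e_2$ and $e_3$. Each of these lines contains a point of $\Delta_j$. So at most $|\Delta_j|$ lines in either direction meet $S_j$, and $|S_j|\le|\Delta_j|^2$. Since $m_k(\mathcal C)\le N^{d-1}|S_{\lfloor k/N\rfloor}|$, we obtain
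$$
\Phi(\mathcal C)\le N^{(d+1)/2}|\Delta|.\tag{4.2}
$$
Now (i) follows from (4.1).

**Step 3: proof of (ii).** Write $n=(J+1)N$ and set $n_0:=3d^2N$. Then $\Lambda_u\subset\{t<n+n_0\}$ whenever $u_1\le J$. On $E_n$, let $S$ be the $*$-connected component of $0$ in
$$
\{u:\ u_1\le J,\ B_u\cap\mathcal C_{n+n_0}\neq\emptyset\}.
$$
This finite set contains the index of every block met by $\mathcal C_n$. Since $\mathcal C_n\ne\mathcal C$, the set $\mathcal C_n$ meets $\Pi_{n-1}$, and so $S$ meets $\{u_1=J\}$.

Let $\bar S$ be the union of $S$ and its reflection in $\{u_1=J\}$. It is $*$-connected, so $\partial^*\bar S$ is connected and symmetric. Folding along $\{u_1=J\}$ shows that $\Delta:=\partial^*\bar S\cap\{u_1\le J\}$ is connected, and that its sites are $*$-adjacent to $S$.

If some $u\in\Delta$ were good, a site of $B_u$ would be joined to $\mathcal C_{n+n_0}$ inside $\Lambda_u$. This would give $u\in S$, a contradiction. The argument with lines in the directions $e_2,e_3$ is unchanged. Hence $\Delta$ is a barrier and (4.2) holds for $\mathcal C_n$. We conclude by (4.1). ∎

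We fix an integer $K$ such that both probabilities in Proposition 4.1 are at most $Ce^{-2an}$ when $s=Kn$.

## 5. Estimates for the Tails of the Irreducible Pieces

The main estimate of the paper is the following.

**Proposition 5.1.** *There are $C,\delta>0$ such that, for every integer $n\geq 0$, the animals in $\mathcal A_n$ with no regeneration edge in $[0,n]$ have total weight at most $Ce^{-(a+\delta)n}$.*

### 5.1. Renormalization

Let $M\ge2$ be an integer, chosen below, and let $n\ge4M$. Set
$$
J:=\Big\lfloor \frac n{4M}\Big\rfloor\ge\frac{n}{8M},\qquad R:=(16KM)^2.
$$
For $0\le j<J$, the $j$-th *window* consists of the levels $4Mj,\dots,4M(j+1)-1$. Its *band* consists of the six central levels $k_j,\dots,k_j+5$, where $k_j:=4Mj+2M-3$.

An animal $V\in\mathcal A_n$ meets every level from $0$ to $n$. We call a window a *neck* of $V$ if the intersection of $V$ with its band has diameter at most $R$.

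**Lemma 5.2.** *One can choose $M$ so that the animals in $\mathcal A_n$ with fewer than $J/4$ necks have total weight at most $Ce^{-257an/256}$.*

*Proof.* By the choice of $K$, it suffices to consider such animals $V$ with $\Phi(V)\le Kn\le 8KMJ$.

Call a window *thin* if the sum of $\sqrt{m_k(V)}$ over its levels is at most $16KM$. At least $J/2$ windows are thin. Hence the set $\mathcal J$ of thin windows that are not necks has at least $J/4$ elements.

A window $j\in\mathcal J$ contains at most $R$ sites of $V$. Choose a level $k_j^-$ among its first $M$ levels, and a level $k_j^+$ among its last $M$ levels, each containing at most $(16K)^2$ sites of $V$.

Partition $\mathbb Z^d$ into slabs, corresponding to the intervals of levels $[k_j^-,k_j^+]$ for $j\in\mathcal J$ and to the maximal intervals of remaining levels. Let $V_1,\dots,V_r$ be the connected components of the intersections of $V$ with these slabs.

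An edge between different parts crosses an interface between two slabs. There are at most $2J$ interfaces, and each borders a chosen level. So each is crossed by at most $2d(16K)^2$ edges with both endpoints in $V$. We have obtained a $b$-splitting with
$$
b:=4d(16K)^2,\qquad r\le bJ+1\le\frac{bn}{2M}.\tag{5.1}
$$
Note that $b$ does not depend on $M$.

We next bound the total span from below. Fix $j\in\mathcal J$. Since $V$ is connected, some part in the slab $[k_j^-,k_j^+]$ meets all the levels of that slab. This part has at most $R$ sites, hence diameter less than $R$. As $j$ is not a neck, a second part meets the band.

The second part is adjacent to the rest of $V$, so it reaches level $k_j^-$ or level $k_j^+$. It therefore meets at least $M-1\ge M/2$ levels. Thus at least $M/2$ levels of the window are met by two parts.

Every level from $0$ to $n$ is met by some part, and $V_i$ meets at most $\operatorname{sp}V_i+2$ levels. Consequently
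$$
\sum_{i=1}^r(\operatorname{sp}V_i+2)\ge n+\frac M2\cdot\frac J4\ge\frac{65}{64}\,n.\tag{5.2}
$$

Apply Proposition 3.1 with this $b$ and with $\theta=129a/130$. By (5.1) and (5.2), the weight under consideration is at most
$$
\sum_{1\le r\le bn/(2M)}D^re^{2\theta r}e^{-65\theta n/64}\le bn\,(De^{2a})^{bn/(2M)}\,e^{-129an/128}.
$$
Since $b$ and $D$ do not depend on $M$, we can choose $M$ with $(De^{2a})^{b/(2M)}\le e^{a/512}$. This proves the lemma. ∎

### 5.2. Forcing Regenerations

We keep this value of $M$. Suppose that window $j$ is a neck of $V$, and write $k=k_j$.

Let $x$ be the lexicographically first site of $V$ in the band. Let $Q\subset\mathbb Z^{d-1}$ be the cube of radius $R$ centred at $(x_2,\dots,x_d)$, and let $Z$ be the intersection of the band with $\mathbb Z\times Q$. Then $Z$ contains all the sites of $V$ in the band. Each level has exactly one site above each point of $Q$, so
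$$
|Z|=L:=6(2R+1)^{d-1}.
$$

Define the *pattern* $Z'\subset Z$ to consist of:

* all sites of $Z$ in the levels $k,\ k+1,\ k+4,\ k+5$;
* the two sites above the centre of $Q$ in the levels $k+2,\ k+3$.

The pattern is connected. To see this, take $y\in Z\cap\Pi_k$ and $e=\pm e_i$ with $i\ge2$, such that $y+e\in\mathbb Z\times Q$. If $y+e$ lies in level $k$ or $k+1$, it belongs to $Z'$. Otherwise it lies in level $k-1$, and $y,\ y+e_1,\ y+e_1+e$ is a path in $Z'$. Hence the two lowest levels of $Z'$ form a connected set. The same holds for the two highest levels, and the central column joins these two sets.

Set $V':=(V\setminus Z)\cup Z'$. The two central sites form a regeneration edge of $V'$.

**Lemma 5.3.** *We have $V'\in\mathcal A_n$ and $w(V')\ge\eta\,w(V)$, where $\eta:=\min(p,q)^{2dL}$.*

*Proof.* Take a configuration in which $V$ is a cluster. Reset the at most $2dL$ edges touching $Z$: open those with both endpoints in $V'$, and close the others. All edges of $\partial V'$ are now closed, and $Z'$ is connected by open edges.

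From any site of $V\setminus Z$, follow an originally open path until it first enters $Z$. It enters at level $k$ or $k+5$, hence at a site of $Z'$. This path is still open. Thus $V'$ is a cluster of the new configuration. Independence of the edges gives $w(V')\ge\eta w(V)$.

Finally, the band lies strictly between levels $0$ and $n$, so $V'\in\mathcal A_n$. ∎

*Proof of Proposition 5.1.* We may assume $n\geq 4M$. Let $\mathcal N$ be the family of animals in $\mathcal A_n$ with at least $J/4$ necks and no regeneration edge in $[0,n]$. By Lemma 5.2, it remains to bound $w(\mathcal N)$.

For $V\in\mathcal N$ and a set $I$ of its necks, let $V_I$ be obtained by inserting the pattern in every window of $I$. The bands are disjoint, so Lemma 5.3 gives $V_I\in\mathcal A_n$ and $w(V_I)\ge\eta^{|I|}w(V)$.

The animal $V_I$ determines $I$. Indeed, $j\in I$ if and only if $V_I$ has a regeneration edge between levels $k_j+2$ and $k_j+3$. This is because that property depends only on those two levels, and $V$ has no such edge.

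The animal $V_I$ also determines the cube $Q$ in each window of $I$. Hence it arises from at most $2^{L|I|}$ animals $V$. It follows that
$$
(1+\eta2^{-L})^{J/4}\,w(\mathcal N)\le\sum_{V\in\mathcal N}\sum_I(\eta2^{-L})^{|I|}w(V)\le\sum_{V\in\mathcal N}\sum_I2^{-L|I|}w(V_I)\le w(\mathcal A_n).
$$
Since $J\ge n/(8M)$, we get $w(\mathcal N)\le C_\theta e^{-(\theta+c)n}$ for every $\theta\in(0,a)$, with $c>0$ independent of $\theta$. Choose $\theta>a-c$. ∎

**Corollary 5.4.** *Each $F\in\{\iota,f_L,f,f_R\}$ satisfies $F(x)e^{h\cdot x}\le Ce^{-c|x|}$.*

*Proof.* It suffices to treat $\iota$. Proposition 5.1 gives $\iota(x)\le Ce^{-(a+\delta)t(x)}$ when $t(x)\geq 0$, and this bound is trivial when $t(x)<0$. By (2.2), also $\iota(x)\le Ce^{-c|x|}$. Take the geometric mean of the two bounds, with exponents $a/(a+\delta)$ and $\delta/(a+\delta)$. ∎

### 5.3. Proof of Theorem 1.1

**Step 1: the boundary of $\mathcal K$.** Write $\hat F(g):=\sum_xF(x)e^{g\cdot x}$. On a small open ball $\mathcal U$ around $h$, Corollary 5.4 holds uniformly with $g\in\mathcal U$ in place of $h$. The four transforms are therefore analytic and positive on $\mathcal U$. By (2.5),
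$$
G=\hat\iota+\hat f_L\,\hat f_R\sum_{j\ge0}\hat f^{\,j}\quad\text{on }\mathcal U.
$$
Thus, for $g\in\mathcal U$, we have $G(g)<\infty$ if and only if $\hat f(g)<1$.

Since $G(sh)<\infty$ for $s\in[0,1)$, we have $\hat f(h)\le1$. Strict inequality would make $h$ an interior point of $\mathcal K$. Hence
$$
\hat f(h)=1.\tag{5.3}
$$

By Lemma 2.3, $h\cdot\nabla\hat f(h)\ge a$, and the Hessian of $\hat f$ is positive definite. After shrinking $\mathcal U$, it follows that $\partial\mathcal K\cap\mathcal U=\{\hat f=1\}\cap\mathcal U$ is an analytic hypersurface with positive definite second fundamental form.

The point $h\in\partial\mathcal K$ was arbitrary, so the first assertion of the theorem holds. In particular, the outer normal is an analytic diffeomorphism from $\partial\mathcal K$ onto $\mathbb S^{d-1}$. If $u\mapsto g(u)$ denotes its inverse, then $\xi(x)=g(x/|x|)\cdot x$.

**Step 2: the renewal sum.** This step is classical (cf. [NS66]), and we include it to make the uniformity clear. Let $\mathcal V\subset\partial\mathcal K\cap\mathcal U$ be a compact neighbourhood of $h$ in $\partial\mathcal K$. For $g\in\mathcal V$, define the probability measure
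$$
\nu_g(y):=\tfrac12\mathbf 1_{\{y=0\}}+\tfrac12f(y)e^{g\cdot y}.
$$
Let $\mu_g=\frac12\nabla\hat f(g)$ be its mean and $\Gamma_g$ its covariance matrix. Then
$$
H_g(y):=e^{g\cdot y}\sum_{j\ge0}f^{*j}(y)=\frac12\sum_{j\ge0}\nu_g^{*j}(y).
$$

The measures $\nu_g$ depend continuously on $g$ and have a uniformly bounded exponential moment. Their common support contains $0$ and generates $\mathbb Z^d$. Their characteristic functions therefore have modulus at most $e^{-c|s|^2}$ for $s\in[-\pi,\pi]^d$, uniformly in $g$. Fourier inversion gives the local limit theorem
$$
\nu_g^{*j}(y)=\frac{\exp\big(-\frac1{2j}(y-j\mu_g)\cdot\Gamma_g^{-1}(y-j\mu_g)\big)+o(1)}{(2\pi j)^{d/2}\sqrt{\det\Gamma_g}},\tag{5.4}
$$
uniformly in $y$ and $g$.

Fourier inversion also gives the bound $Cj^{-d/2}$ for the $j$-fold convolutions of all sufficiently small exponential tilts of $\nu_g$. Tilting by a vector of length $c/\sqrt j$ in the direction of $y-j\mu_g$ yields
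$$
\nu_g^{*j}(y)\le Cj^{-d/2}\exp\big(-c|y-j\mu_g|/\sqrt j\big).\tag{5.5}
$$
Summing over $j$, and using $|y-j\mu_g|\ge\big||y|-j|\mu_g|\big|$, we get
$$
H_g(y)\le C(1+|y|)^{-(d-1)/2}.\tag{5.6}
$$

Now let $|x|\to\infty$ with $g=g(x/|x|)\in\mathcal V$. Then $x=j_0\mu_g$, where $j_0:=|x|/|\mu_g|$. Fix $y\in\mathbb Z^d$. In the sum defining $H_g(x-y)$, use (5.4) for $|j-j_0|\le A\sqrt{j_0}$. By (5.5), the other terms contribute at most $Ce^{-cA}j_0^{-(d-1)/2}$ for large $|x|$. Evaluating the Gaussian Riemann sum and letting $A\to\infty$ gives, uniformly in $g$,
$$
H_g(x-y)=\frac{1+o(1)}{2\,(2\pi j_0)^{(d-1)/2}\sqrt{(\mu_g\cdot\Gamma_g^{-1}\mu_g)\det\Gamma_g}}.\tag{5.7}
$$

**Step 3: conclusion.** By (2.5),
$$
\tau(x)e^{\xi(x)}=\iota(x)e^{g\cdot x}+\sum_y(f_L*f_R)(y)\,e^{g\cdot y}\,H_g(x-y).
$$
The first term is exponentially small. Corollary 5.4 and (5.6) allow us to insert (5.7) in the sum, by dominated convergence. We obtain the stated asymptotics, with
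$$
\Psi(u)=\frac{\hat f_L(g)\,\hat f_R(g)}{2\sqrt{(\mu_g\cdot\Gamma_g^{-1}\mu_g)\det\Gamma_g}}\Big(\frac{|\mu_g|}{2\pi}\Big)^{(d-1)/2},\qquad g=g(u).
$$
This function is positive and analytic near the normal direction at $h$.

Finitely many such neighbourhoods cover $\mathbb S^{d-1}$. The local formulas agree on overlaps, because each is the limit of $|x|^{(d-1)/2}e^{\xi(x)}\tau(x)$ as $|x|\to\infty$ and $x/|x|\to u$. ∎

## 6. On the Critical Bias

Fix $\ell\in\mathbb S^{d-1}$. In this section $h$ is the point of $\partial\mathcal K$ in the direction $\ell$, so that $h=|h|\ell$.

We use the following results of [FH14, Section 1.2]. Let $\mathcal B_u$ be the event that $\mathcal C$ is infinite, but no infinite self-avoiding open path from $0$ stays in $\{x\cdot\ell\ge-u\}$. Then
$$
\zeta:=-\lim_{u\to\infty}u^{-1}\log\mathbb P[\mathcal B_u]\in(0,\infty),\qquad \lambda_c(\ell)=\zeta/2,\tag{6.1}
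$$
and $v\cdot\ell>0$ for $\lambda<\lambda_c(\ell)$.

### 6.1. The Backtracking Exponent

**Lemma 6.1.** *We have $\zeta\ge|h|$.*

*Proof.* By the symmetry $x\mapsto-x$, we have $\mathbb P[\mathcal B_u]\le\mathbb P[E_n]$ whenever $n+n_0\le|h|u/a$. It therefore suffices to prove that $\limsup n^{-1}\log\mathbb P[E_n]\le-a$ along the multiples of $N$.

Fix $\varepsilon\in(0,1)$ and let $n$ be large. On $E_n\cap\{\Phi(\mathcal C_n)\le Kn\}$, some level $k\in[(1-\varepsilon)n,n-1]$ contains at most $(2K/\varepsilon)^2$ sites of $\mathcal C_n$. For this $k$, the event
$$
F_k:=\big\{|\mathcal C_{k+1}|<\infty,\ 1\le m_k(\mathcal C_{k+1})\le(2K/\varepsilon)^2\big\}
$$
occurs.

The event $F_k$ depends only on the edges inside $\{t<k+1\}$. Given these edges and $F_k$, all edges from $\mathcal C_{k+1}$ to $\Pi_{k+1}$ are closed with probability at least $c_\varepsilon>0$. In that case $\mathcal C=\mathcal C_{k+1}\in\mathcal A_k$. Hence $\mathbb P[F_k]\le w(\mathcal A_k)/c_\varepsilon$.

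By Proposition 4.1(ii) and (2.3),
$$
\mathbb P[E_n]\le Ce^{-2an}+C_{\varepsilon,\theta}\,n\,e^{-\theta(1-\varepsilon)n}.
$$
Let $n\to\infty$, and then $\varepsilon\downarrow0$ and $\theta\uparrow a$. ∎

The renewal structure also gives a lower bound on the weight of dead ends, with no polynomial loss.

**Lemma 6.2.** *There are $B,c>0$ with the following property. For an integer $r\ge1$ and $\beta\in[0,1)$, let $\mathcal T(r,\beta)$ be the family of animals $V\ni0$ such that*
$$
t\ge1\text{ on }V\setminus\{0\},\qquad r\le\beta+\max_Vt<r+1,\qquad\sum_{x\in V}e^{-h\cdot x}\le B .
$$
*Then $w(\mathcal T(r,\beta))\ge ce^{-ar}$.*

*Proof.* For an irreducible animal $U$ with highest site $z$, set
$$
Y(U):=z+e_1,\qquad \mathsf Q(U):=pq^{-2}w(U)e^{h\cdot Y(U)}.
$$
By (5.3), $\mathsf Q$ is a probability measure. Under $\mathsf Q$, both $t(Y)$ and $|U|$ have finite mean, by Proposition 5.1, (2.2) and Hölder's inequality.

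Let $U_1,U_2,\dots$ be independent with law $\mathsf Q$, and put $Y_j:=Y(U_1)+\dots+Y(U_j)$, with $Y_0=0$. Fix an integer $A$. The increments of $t(Y_j)$ are at least $1$. So the probability that this sequence misses $[r-1-A,r-1]$ is at most $\sum_{i\ge A}\mathsf Q[t(Y)>i]$. Also, $\sum_i|U_i|e^{-ai}$ has finite mean.

For $A$ large, independently of $r$, it follows that the finite words $(U_1,\dots,U_j)$, $j\ge0$, satisfying
$$
r-1-A\le t(Y_j)\le r-1,\qquad\sum_{i\le j}|U_i|e^{-ai}\le A
$$
have total mass $\sum\prod_i\mathsf Q(U_i)\ge1/2$.

Given such a word, concatenate one singleton, then $U_1,\dots,U_j$, and then $m$ more singletons. The resulting animal $V$ has highest site $Y_j+me_1$. Choose $m\in[1,A+1]$ so that $r\le\beta+t(Y_j)+m<r+1$. Then $V\in\mathcal T(r,\beta)$ with $B=2A+2$. By (2.4),
$$
w(V)=\frac{q^2}{p}\,e^{-a(t(Y_j)+m+1)}\,\mathsf Q(\{0\})^{m+1}\prod_{i\le j}\mathsf Q(U_i)\ge ce^{-ar}\prod_{i\le j}\mathsf Q(U_i).
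$$
The pair $(V,m)$ determines the word, so each $V$ arises at most $A+1$ times. Summing over the words proves the lemma. ∎

### 6.2. Zero Speed at the Critical Bias

Take $\lambda=|h|/2$, so that an open edge $\{x,y\}$ has conductance $e^{h\cdot(x+y)/2}$. Let $\pi(x)$ be the sum of the conductances at $x$. If $x$ is not isolated, then
$$
e^{-a/2}e^{h\cdot x}\le\pi(x)\le2d\,e^{a/2}e^{h\cdot x}.\tag{6.2}
$$

Let $P_0$ be the joint law of the percolation and the walk, without conditioning on $|\mathcal C|=\infty$. The walk stays at $0$ if $0$ is isolated. For $k\ge0$, let $T_k$ be the hitting time of $\Pi_k$. Let $\mathcal G_k$ be generated by the path up to time $T_k$ and by the edges touching $\{t<k\}$.

**Lemma 6.3.** *There is $c_1>0$ such that, for all $k\ge0$ and $r\ge1$, on $\{T_k<\infty\}$,*
$$
P_0\big[T_{k+r}<\infty,\ T_{k+r+1}-T_{k+r}\ge c_1e^{ar}\ \big|\ \mathcal G_k\big]\ge c_1e^{-ar}.
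$$

*Proof.* The steps before $T_k$ use only edges touching $\{t<k\}$. Given $\mathcal G_k$, the edges inside $\{t\ge k\}$ therefore keep their product law.

Let $y:=X_{T_k}$ and $\beta:=t(y)-k$. By Lemma 6.2, with conditional probability at least $ce^{-ar}$, the cluster of $y$ in $\{t\ge k\}$ is $y+V$ for some $V\in\mathcal T(r,\beta)$. Fix such a configuration.

All sites of $y+V$ other than $y$ have height at least $k+1$. So the walk can enter or leave $y+V$ only through $y$. Let $z$ be a highest site of $y+V$. It lies in $\Pi_{k+r}$.

A self-avoiding open path from $y$ to $z$ in $y+V$ has resistance at most $Be^{a/2}e^{-h\cdot y}$. The probability of reaching $z$ from $y$ before returning to $y$ equals the effective conductance between them in $y+V$, divided by $\pi(y)$. By (6.2), it is at least $(2dBe^a)^{-1}$. On this event the walk stays in $y+V$ until it reaches $z$.

By reversibility, the walk started at $z$ is at $y$ at any given time with probability at most $\pi(y)/\pi(z)\le Ce^{-ar}$. With probability at least $1/2$, it therefore avoids $y$ for $\lfloor e^{ar}/(2C)\rfloor$ steps. During these steps it remains in $y+V$, and so below level $k+r+1$. The strong Markov property completes the proof. ∎

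*Proof of Theorem 1.2.* Let $E_{k,r}$ be the union of $\{T_k=\infty\}$ and the event in Lemma 6.3. Then
$$
E_{k,r}\in\mathcal G_{k+r+1},\qquad P_0[E_{k,r}\mid\mathcal G_k]\ge c_1e^{-ar}.
$$
As $k$ runs through a residue class modulo $r+1$, the indicators of these events dominate independent Bernoulli variables with parameter $c_1e^{-ar}$. For large $n$ and $1\le r\le(\log n)/(2a)$, Chernoff's bound gives
$$
P_0\Big[\#\{k<n:E_{k,r}\text{ occurs}\}<\tfrac12c_1ne^{-ar}\Big]\le(r+1)\exp\Big(-\frac{c\sqrt n}{\log n}\Big).
$$
By the Borel–Cantelli lemma, almost surely none of these deviations occurs once $n$ is large.

Every $s\ge0$ satisfies
$$
s\ge(1-e^{-a})\sum_{r\ge1}c_1e^{ar}\,\mathbf 1_{\{s\ge c_1e^{ar}\}}.
$$
Apply this to each increment $T_{i+1}-T_i$ with $i<2n$. Almost surely, for large $n$, either $T_{2n}=\infty$ or
$$
T_{2n}\ge(1-e^{-a})\sum_{1\le r\le(\log n)/(2a)}c_1e^{ar}\cdot\tfrac12c_1ne^{-ar}\ge c\,n\log n .
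$$
Hence, almost surely,
$$
X_n\cdot\ell\le Cn/\log n\quad\text{for all large }n.\tag{6.3}
$$

The Carne–Varopoulos inequality [Ca85] bounds the quenched probability of $\{X_n=x\}$ by
$$
2\sqrt{\pi(x)/\pi(0)}\;e^{-|x|^2/(2n)}.
$$
Fix $\varepsilon>0$. By (6.2), the event $\{|X_n|\ge\varepsilon n,\ X_n\cdot\ell\le Cn/\log n\}$ then has exponentially small probability. Together with (6.3), this gives $X_n/n\to0$ almost surely. These almost sure statements remain true after conditioning on $|\mathcal C|=\infty$.

We have shown that $v=0$ at $\lambda=|h|/2$. Since the speed is positive below $\lambda_c(\ell)$, it follows that $\lambda_c(\ell)\le|h|/2$. Lemma 6.1 and (6.1) give the opposite inequality. Thus $2\lambda_c(\ell)\ell=h\in\partial\mathcal K$, and both $v=0$ and (6.3) hold at the critical bias. ∎
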